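# MEASURE RIGIDITY AND ARITHMETICITY FOR SMOOTH $\mathbb Z^d$-ACTIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $\mu$ be an ergodic measure for a $C^\infty$ action of $\mathbb Z^d$ on a closed manifold $M$. We show that the entropy along a coarse Lyapunov foliation is carried by smooth measures on submanifolds, up to a defect bounded by the entropy along the opposite foliation. No assumption is made on multiplicities, resonances, or zero exponents.

For totally non-symplectic actions, we deduce that all unstable conditional measures are equivalent to volume on submanifolds. If moreover $\mu$ is hyperbolic and has dimension greater than $\dim M-1$, then $\mu$ is absolutely continuous and, up to finite index, the action is measurably isomorphic to an affine action on a finite quotient of a nilmanifold.

## 1. INTRODUCTION

The purpose of this paper is to prove a measure rigidity theorem for arbitrary $C^\infty$ actions of $\mathbb Z^d$, and to deduce that a large class of non-uniformly hyperbolic actions is algebraic. These results are Theorems 2.1, 2.2, and 2.3 below.

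For algebraic actions of higher-rank abelian groups, positive entropy tends to force conditional measures to be Haar measures on orbits of subgroups [Rud, KSp]. The non-linear theory was begun by Kalinin and Katok [KK]. Kalinin, Katok, and Rodriguez Hertz [KKRH] proved the following dichotomy for hyperbolic measures: if a Lyapunov exponent is simple and no other exponent is proportional to it, then the conditional measures on the corresponding curves are either atomic or equivalent to Lebesgue measure.

When all exponents are of this kind, Katok and Rodriguez Hertz [KRH1] deduced absolute continuity from a full entropy condition. They conjectured that, without that condition, unstable conditional measures are Lebesgue on submanifolds. They also proposed extending the theory to multiple and positively proportional exponents. In [KRH2] they showed that a positive entropy action of $\mathbb Z^{m-1}$ on an $m$-manifold, with exponents in general position, is measurably affine, and they anticipated a similar statement in lower rank. See [Uzm] for flows and [ABZ] for a use of the one-dimensional argument in the Zimmer program.

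The restriction to simple exponents has a definite source. The algebraic argument uses that the kernel of an exponent acts isometrically on the corresponding leaves. For a non-linear action it acts only with zero exponents. On one-dimensional leaves the time change of [KKRH] removes the distortion. In higher dimension a time change controls neither shear nor eccentricity.

We replace isometry and recurrence by an entropy count, starting from the product formula for entropy of Brown, Rodriguez Hertz, and Wang [BRHW]. The main steps are the following.

(1) We lift leafwise measures to a unipotent group of normal form coordinate changes, and show that the lifts are invariant under holonomy (Section 4). For homogeneous actions such invariance is due to [EK, Lin], and for simple exponents to [KRH1].

(2) We show that the *shape* of a leafwise measure, meaning its class modulo coordinate changes, is measurable with respect to a factor of small entropy (Section 5). This is the key point. The distortion may be unbounded, but it is subexponential, so recording it at sparse times costs almost no entropy. The resulting inequality is a non-linear counterpart of the symmetry of entropy theorem of Einsiedler and Lindenstrauss [EL] for homogeneous spaces.

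(3) We assemble the groups acting on individual leaves into one nilpotent group, and show that it is essentially transitive (Sections 6 and 7). Here we borrow the developing map from [KRH2] and the circular ordering of exponents from [SV].

We say nothing about zero entropy measures. When opposite foliations both carry entropy we obtain only an inequality, which is sharp for products of rank-one systems. Unlike [KKRH, KRH1, KRH2], we require $C^\infty$ regularity.

## 2. STATEMENT OF RESULTS

Throughout, $M$ is a closed manifold, $\alpha\colon\mathbb Z^d\to\mathrm{Diff}^\infty(M)$ is an action, and $\mu$ is an ergodic, $\alpha$-invariant Borel probability measure. Let $\mathcal L\subset(\mathbb R^d)^*$ be the set of Lyapunov exponents, with Oseledets subspaces $E_\lambda(x)$ of dimension $m_\lambda$. We call $\mu$ *hyperbolic* if $0\notin\mathcal L$, and $n\in\mathbb Z^d$ *regular* if no non-zero exponent vanishes at $n$.

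A *coarse exponent* $\chi$ is a class of positively proportional non-zero exponents. It has a foliation $W^\chi$ and leafwise measures $\mu^\chi_x$. For $\chi(n)>0$, let $h^\chi(n)$ be the entropy of $\alpha(n)$ along $W^\chi$; see Section 3.1. Write $-\chi$ for the class of exponents negatively proportional to $\chi$. If this class is empty, put $h^{-\chi}=0$.

### 2.1. Measure rigidity along coarse manifolds.

Our first result has no further hypotheses.

**Theorem 2.1.** *For every coarse exponent $\chi$ there is an $\alpha$-invariant measurable subfoliation $V^\chi$ of $W^\chi$ with the following properties.*

(a) *$V^\chi(x)$ is a properly embedded $C^\infty$ submanifold of $W^\chi(x)$. In normal form coordinates it is a free orbit of a unipotent group preserving $\mu_x^\chi$. In particular, the conditional measures of $\mu$ along $V^\chi$ are smooth and positive.*

(b) *$T_xV^\chi(x)=\bigoplus_{\lambda\in\chi}V_\lambda(x)$, where $V_\lambda(x)\subset E_\lambda(x)$ has constant dimension $d_\lambda$.*

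(c) *Whenever $\chi(n)>0$,*
$$0\le h^\chi(n)-\sum_{\lambda\in\chi}d_\lambda\lambda(n)\le h^{-\chi}(-n).\tag{1}$$

(d) *If $h^{\chi}=0$ or $h^{-\chi}=0$, then $\mu^\chi_x$ is a smooth positive measure on $V^\chi(x)$.*

For the product of two Anosov diffeomorphisms of $\mathbb T^2$, equipped with Gibbs measures whose stable and unstable conditional measures are singular, $V^\chi$ is trivial and the upper bound in (1) is attained.

### 2.2. Totally non-symplectic actions.

We say $\mu$ is *totally non-symplectic* (TNS) if no two non-zero exponents are negatively proportional.

**Theorem 2.2.** *Suppose $\mu$ is TNS or, more generally, that for every $\chi$ one of $h^\chi,h^{-\chi}$ vanishes. Then for every $n\in\mathbb Z^d$, the conditional measure of $\mu$ on almost every unstable manifold of $\alpha(n)$ is equivalent to the Riemannian volume on a properly embedded $C^\infty$ submanifold tangent to $\bigoplus_{\lambda(n)>0}V_\lambda$. Moreover,*
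$$h_\mu(\alpha(n))=\sum_{\lambda(n)>0}d_\lambda\lambda(n).\tag{2}$$
*If $\mu$ is hyperbolic, its pointwise dimension $\dim\mu$ is the integer $\sum_\lambda d_\lambda$.*

For $C^\infty$ actions of $\mathbb Z^d$, this proves the conjecture of [KRH1, §2.1] mentioned above, and removes its assumption that coarse Lyapunov subspaces are one-dimensional.

### 2.3. Arithmeticity.

**Theorem 2.3.** *Suppose $\mu$ is hyperbolic and TNS. The following are equivalent:*

(1) *$\mu$ is absolutely continuous;*

(2) *$\dim\mu>\dim M-1$;*

(3) *for some regular $n$, the supports of the stable and unstable conditional measures of $\alpha(n)$ have non-empty interior in their leaves.*

*If these hold, there are*

- *a finite-index subgroup $Z\subset\mathbb Z^d$ and a $Z$-invariant set $M_0$ whose translates by $\mathbb Z^d/Z$ partition $M$ mod $0$;*
- *a simply connected nilpotent Lie group $N$ and a group $\Lambda\subset N\rtimes\mathrm{Aut}(N)$ containing a lattice of $N$ with finite index;*
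- *a measurable, $\Lambda$-invariant map $\varphi\colon N\to M_0$*

*such that $\varphi$ induces an isomorphism from an affine action of $Z$ on $(\Lambda\backslash N,\mathrm{Haar})$ to the action of $Z$ on $(M_0,\mu)$. For $n\in Z$, on almost every unstable leaf in $N$ the map $\varphi$ agrees almost everywhere with a $C^\infty$ diffeomorphism onto an unstable manifold of $\alpha(n)$. The numbers $e^{\lambda(n)}$, $n\in Z$, are absolute values of algebraic units.*

There is no relation here between $d$ and $\dim M$. The blow-up examples discussed in [KRH2] show that $\Lambda$ need not act freely and that the isomorphism need not be a homeomorphism.

**Corollary 2.4.** *Suppose some $\alpha(n)$ is a transitive Anosov diffeomorphism, and that its measure of maximal entropy $\mu$ is TNS. Then $\mu$ is absolutely continuous and the conclusion of Theorem 2.3 holds.*

## 3. PRELIMINARIES

All points of $M$ are taken in an invariant set of full measure, which we shrink as needed.

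### 3.1. Leafwise measures and entropy.

Call $I\subset\mathcal L$ *admissible* if $I=\{\lambda:\lambda(n)>0\text{ for all }n\in\Sigma\}$ for some finite non-empty $\Sigma\subset\mathbb Z^d$. Coarse exponents and the empty set are admissible. Let $C(I)$ be the set of $n\in\mathbb Z^d$ at which all $\lambda\in I$ are positive. Intersecting unstable foliations gives an $\alpha$-invariant measurable foliation $W^I$ tangent to $E^I=\bigoplus_{\lambda\in I}E_\lambda$, which depends only on $I$ [BRHW, §§4, 14].

Let $n\in C(I)$ and $T=\alpha(n)$. There is an *increasing generator* $\xi$ for $W^I$ and $T$. This is a measurable partition such that $\xi(x)$ is a neighborhood of $x$ in $W^I(x)$, the partitions $T^{-k}\xi$ increase to the point partition, and the atoms of $T^k\xi$ exhaust the leaves.

The conditional measures on these atoms patch together to a Radon measure $\mu_x^I$ on $W^I(x)$. Up to a scalar, it depends only on the leaf and is $\alpha$-equivariant. If the atoms of a measurable partition lie in leaves and have finite positive leafwise measure, then its conditional measures are normalized restrictions of $\mu^I_x$.

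**Theorem 3.1** ([BRHW, Claim 12.1, Theorem 13.1, Lemma 14.9]). *The number $h^I(n)=H_\mu(T^{-1}\xi\mid\xi)$ is finite, independent of $\xi$, and linear in $n\in C(I)$. Moreover,*
$$h^I(n)=\sum_{\chi\subset I}h^\chi(n)\quad(n\in C(I)),\qquad h_\mu(\alpha(n))=\sum_{\chi(n)>0}h^\chi(n)\quad(n\in\mathbb Z^d).$$

We will compute $h^I$ using first return maps.

**Lemma 3.2.** *Let $T_K$ be the first return map of $T$ to a set $K$, with return time $k(x)$. Let $B(x)\subset W^I(x)$, $x\in K$, be a measurable family of sets of finite positive leafwise measure, with $T^{-k(x)}B(T_Kx)\subset B(x)$. Then*
$$\int_K\log\frac{\mu_x^I(B(x))}{\mu^I_x(T^{-k(x)}B(T_Kx))}\,d\mu=h^I(n)\int_Kk\,d\mu.$$

*Proof.* Let $j$ be the conditional information of $T^{-1}\xi$ given $\xi$, and put $\beta(x)=\log\big(\mu_x^I(B(x))/\mu_x^I(\xi(x))\big)$. The integrand is non-negative and equals
$$\beta(x)-\beta(T_Kx)+\sum_{0\le i<k(x)}j(T^ix).$$
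Applied to $K=M$ and the atoms of $\alpha(-m)\xi$, this identity shows that $j\circ\alpha(m)$ is $T$-cohomologous to $j$. The Birkhoff average of $j$ is therefore $\alpha$-invariant, and so equals $h^I(n)$ almost everywhere. The lemma follows from the ergodic theorem and recurrence. $\square$

### 3.2. Resonance charts.

Fix an admissible $I$. Let $\mathbf E_\lambda=\mathbb R^{m_\lambda}$ and $\mathbf E^I=\bigoplus_{\lambda\in I}\mathbf E_\lambda$. For $t\in\mathbb R^d$, the *dilation* $\delta_t$ multiplies $\mathbf E_\lambda$ by $e^{\lambda(t)}$. A polynomial $f$ has *weight* $w\in(\mathbb R^d)^*$ if $f\circ\delta_t=e^{w(t)}f$. A polynomial vector field $X$ has weight $w$ if $(\delta_t)_*X=e^{w(t)}X$.

Let $R$ be the group of polynomial automorphisms of $\mathbf E^I$ commuting with all dilations. It is a real linear algebraic group, and the dilations are central in it.

For admissible $J\subset I$, let $\mathfrak u_J$ be the span of the polynomial vector fields on $\mathbf E^I$ whose weights are non-zero elements of the convex cone generated by $J$. This Lie algebra is finite-dimensional and nilpotent. It generates a unipotent group $U_J$ of polynomial automorphisms, normalized by $R$. Both $R$ and $U_J$ preserve $\mathbf E^J$. Write $U=U_I$ and $G=U\rtimes R$.

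Functions $a_k(x)>0$ are *subexponential along returns* of $T$ if there are sets $K_1\subset K_2\subset\cdots$ with conull union such that, for every $j$ and almost every $x$, we have $\limsup k^{-1}\log a_k(x)\le0$ as $k\to\infty$ with $T^kx\in K_j$.

**Proposition 3.3.** *There is a measurable family of $C^\infty$ diffeomorphisms $\Psi_x\colon\mathbf E^I\to W^I(x)$, with $\Psi_x(0)=x$ and $D_0\Psi_x(\mathbf E_\lambda)=E_\lambda(x)$, such that the following hold.*

(a) *$c(m,x):=\Psi_{\alpha(m)x}^{-1}\circ\alpha(m)\circ\Psi_x$ lies in $R$ for all $m\in\mathbb Z^d$.*

(b) *In every rational representation of $R$, the norms $\|(\delta_{km}^{-1}c(km,x))^{\pm1}\|$ are subexponential along returns of $\alpha(m)$.*

(c) *For admissible $J\subset I$ we have $\Psi_x(\mathbf E^J)=W^J(x)$. For $y\in W^J(x)$,*
$$\Psi_x^{-1}\Psi_y=u(x,y)\,r(x,y),\qquad u(x,y)\in U_J,\quad r(x,y)\in R.$$

(d) *Any other family satisfying (a) has the form $\Psi_x\circ r_x$ with $r_x\in R$.*

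This is a form of the non-stationary normal form theorem of Kalinin–Sadovskaya [KS] and Melnick [Mel]. We derive it from [KS].

*Proof.* Suppose first that $I$ is the set of exponents positive at a regular $n$. Let $\mathcal P$ be the span of the monomials whose weight satisfies $w(n)\le\max_{\lambda\in I}\lambda(n)$, filtered by the value $w(n)$. Moving $n$ in its Weyl chamber, we may assume that distinct weights of $\mathcal P$ take distinct values at $n$.

The polynomial automorphisms preserving the filtered space $\mathcal P$ are the *sub-resonance maps*. They form a group $U_n\rtimes R$, where $U_n$ is generated by the fields whose weight is positive at $n$. By [KS, Theorem 2.5 and Corollary 2.4], there are $C^\infty$ charts $\Psi_x$ for which all $c(m,x)$, and all $\Psi_x^{-1}\Psi_y$ with $y\in W^I(x)$, are sub-resonance maps. (In [KS] the single diffeomorphism is assumed ergodic. The construction proceeds orbit by orbit, and uses ergodicity only to have constant exponents, which we have.)

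Thus $\alpha$ acts linearly on the bundle $\mathcal P(x)=\mathcal P\circ\Psi_x^{-1}$. Let $K$ be a compact set on which $x\mapsto\Psi_x$ is continuous. If $x$ and $\alpha(km)x$ lie in $K$, the coefficients of $c(km,x)$ are bounded by $Ce^{C|k|}$, since they are determined by a jet of $\alpha(km)$. By Kac's formula, Oseledets' theorem applies to the cocycles induced on such sets.

The filtration of $\mathcal P(x)$ by order of vanishing at $x$ is invariant, and its quotients lie in symmetric powers of $E^I(x)^*$. Hence the Oseledets splitting for $\alpha(n)$ has the form $\bigoplus_w\mathcal P_w(x)$, where $\mathcal P_w(x)$ has exponent $-w(n)$ and dimension equal to the number of monomials of weight $w$. This splitting refines the filtration by $w(n)$, and it is $\alpha$-invariant by commutativity. The filtration by order of vanishing then shows that $-w(m)$ is the only exponent of $\alpha(m)$ on $\mathcal P_w(x)$. Comparing forward and backward growth rates gives $\mathcal P_w(x)\mathcal P_{w'}(x)\subset\mathcal P_{w+w'}(x)$ whenever $w+w'$ is a weight of $\mathcal P$.

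For each $\lambda\in I$, choose functions in $\mathcal P_\lambda(x)$ whose differentials form a basis of $E_\lambda(x)^*$. They are the coordinates of a new chart, which differs from the old one by a sub-resonance map. In the new chart $\mathcal P_w(x)$ is spanned by the monomials of weight $w$. This gives (a) and (b).

For (c), let $m\in C(J)$. By (b), $\alpha(-km)$ contracts compact subsets of $\Psi_x(\mathbf E^J)$ exponentially along returns. It then does so at all times, since the gaps between returns are $o(k)$. So $\Psi_x(\mathbf E^J)$ is a neighborhood of $x$ in $W^J(x)$. By contraction and recurrence it is the whole leaf.

Let $y\in W^J(x)$, and write the $U_n$-component of $\Psi_x^{-1}\Psi_y$ as $\exp\sum X_w$. If $K$ is large enough, then $x_k=\alpha(-km)x$ and $y_k=\alpha(-km)y$ both lie in $K$ for infinitely many $k$. Along these times $\Psi_{x_k}^{-1}\Psi_{y_k}\to\mathrm{id}$. Its $U_n$-component is $\exp\sum\mathrm{Ad}(c(-km,x))X_w$, so by (b) we have $X_w=0$ whenever $w(m)<0$. As $m\in C(J)$ is arbitrary, only weights in the cone generated by $J$ occur. This proves (c).

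A general admissible $I$ is contained in a set of the kind just treated, and we restrict the charts to $\mathbf E^I$.

For (d), let $\Psi'$ be another family, with cocycle $c'$. The filtration by order of vanishing shows that $c'$ also satisfies (b). The maps $\phi_x=\Psi_x^{-1}\Psi_x'$ intertwine $c'$ and $c$. By (b) and recurrence, their action on jets at $0$ preserves weights. So the Taylor series of $\phi_x$ is an element $r_x\in R$. The map $r_x^{-1}\phi_x$ is infinitely tangent to the identity, and $c'(-km,x)$ conjugates it to the corresponding map at $\alpha(-km)x$. For $m\in C(I)$, along returns, this gives $|r_x^{-1}\phi_x(z)-z|=O(e^{Ck-q\kappa k})$ for every $q$, with $C,\kappa>0$ independent of $q$. Hence $\phi_x=r_x$. $\square$

A measurable family $Y_x$ in a space on which $R$ acts is *equivariant* if $Y_{\alpha(m)x}=c(m,x)Y_x$. We say *graded* for invariant under the dilations.

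**Lemma 3.4.** *In a rational representation of $R$, every equivariant family of subspaces $Y_x$ is graded. So is every equivariant family of vectors, or of linear functionals on $Y_x$.*

*Proof.* A non-zero component of weight $w\ne0$ of an equivariant vector or functional would, by (b), have norm growing exponentially along the returns of some element. This contradicts recurrence. For subspaces, apply the same argument to the ratio of the norms of two weight components of the Plücker vector. $\square$

## 4. NESTED BOXES AND HOLONOMY INVARIANCE

### 4.1. Lifted leafwise measures.

Let $I$ be admissible and non-empty. A coarse exponent $\chi\subset I$ is *extreme* if there is $b\in\mathbb R^d$ with $\chi(b)=0$ and $\lambda(b)>0$ for all $\lambda\in J:=I\smallsetminus\chi$. Extreme exponents exist, and $J$ is admissible. Fix such $\chi$ and $b$.

The group $G$ acts on $U=G/R$ by left translations and automorphisms. For $*\in\{I,J,\chi\}$, let $\nu^*_x$ be the image of $\mu_x^*$ under $y\mapsto u(x,y)$. Since $\Psi_x(u(x,y)\cdot0)=y$, this is a Radon measure on $U$. We have
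$$\nu^*_{\alpha(m)x}\propto c(m,x)\,\nu^*_x,\qquad \nu_x^*\propto(\Psi_x^{-1}\Psi_y)\,\nu^*_y\quad\text{for }y\in W^*(x).\tag{3}$$
In particular, the identity $e$ lies in the support of $\nu^*_x$ for almost every $x$.

The weights with $w(b)>0$ span an ideal of $\mathfrak u_I$. Let $U_+$ be the corresponding subgroup. Every $u\in U$ is uniquely a product $u_+u_\chi$ with $u_+\in U_+$ and $u_\chi\in U_\chi$. We have $U_J\subset U_+$ and $U_+\cdot0\subset\mathbf E^J$. By Proposition 3.3(c), two points $y,y'\in W^I(x)$ lie in the same $W^J$-leaf exactly when $u(x,y)$ and $u(x,y')$ have the same coordinate $u_\chi$. They lie in the same $W^\chi$-leaf exactly when the coordinates $u_+$ agree.

The *extended leaf* $\widetilde W(x)=\Psi_xG/R$ depends only on $W^I(x)$. It projects to $W^I(x)$ by evaluation at $0$, and $y\mapsto\tilde y=\Psi_yR$ is a measurable section. Each chart identifies $\widetilde W(x)$ with $U$. A *box* is a subset of $\widetilde W(x)$ that is a product in the coordinates $(u_+,u_\chi)$. Since $G$ preserves both coset foliations, this notion is independent of the chart and is $\alpha$-invariant.

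### 4.2. Construction of nested boxes.

Fix $n\in C(I)$ and $T=\alpha(n)$. If $h^I(n)=0$, then $\mu^I_x$ is a point mass and Propositions 4.2 and 4.3 below are trivial. So assume $h^I(n)>0$. Then almost no point is $T$-periodic. Almost no leaf is $T$-periodic either, since backward orbits in such a leaf converge to a periodic orbit.

**Lemma 4.1.** *There is a measurable family of disjoint, open, relatively compact boxes $\Omega$, each with a base point $o$ in its leaf, with the following properties.*

(1) *The set $K$ of points $y$ with $\tilde y$ in one of the boxes has positive measure.*

(2) *For $k\ge1$ and boxes $\Omega,\Omega'$ of the family, $T^{-k}\Omega$ is either contained in $\Omega'$ or disjoint from it.*

(3) *In the charts $\Psi'_y=\Psi_y\,r(o,y)^{-1}$, the $R$-valued cocycle of $T_K^{-1}$ is constant on boxes and log-integrable.*

(4) *For almost every $x\in K$, the boxes $T^{-k}\Omega$ containing $\tilde x$ shrink to $\tilde x$ as $k\to+\infty$ and exhaust $\widetilde W(x)$ as $k\to-\infty$.*

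*Proof.* Choose measurably a typical point $o$ in each atom of an increasing generator $\xi$. Restrict to a positive measure set of atoms for which $\Psi_o$ lies in a fixed compact set of $C^\infty$ immersions, and $\Psi_o(B(2\rho_0))\subset\xi(o)$ for a fixed ball $B(2\rho_0)\subset\mathbf E^I$. Let $D$ be the union of these disjoint plaques.

Put $\|u_+u_\chi\|=\max(|\log u_+|,|\log u_\chi|)$. For small $\rho$, let $\Omega(o)$ be the box $\{\|u\|<\rho\}$ in the chart $\Psi_o$. Its closure projects into $\Psi_o(B(\rho_0))$, and it has positive $\nu_o^I$-measure.

Suppose $x$ and $T^{-k}x$ lie in $D$, with base points $o$ and $o'$. The element $g=\Psi_{o'}^{-1}T^{-k}\Psi_o$ of $G$ and its inverse are determined by their jets at points of $B(2\rho_0)$. So their coefficients are bounded by $Ce^{Ck}$. The $R$-component of $g$ is the cocycle $c'$ in the charts $\Psi'$, which is therefore log-integrable when induced on $D$.

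By Kingman's theorem, $k^{-1}\log\|(\delta_{kn}c'(-kn,x))^{\pm1}\|$ converges along all returns to $D$. By Proposition 3.3(b) the limit is $0$. Hence there is $\kappa>0$ such that, for large $k$, the map $g$ contracts a left-invariant metric on $U$ by a factor $e^{-2\kappa k}$.

We choose $\rho$ as in [LS]. Let $v(y)=\|u(o,y)\|$ for $y\in D$. By Fubini's theorem, almost every $\rho$ satisfies
$$\sum_k\mu\{y\in D:|v(y)-\rho|\le e^{-\kappa k}\}<\infty.$$
Fix such a $\rho$. Say that $\Omega'$ *cuts* $\Omega$ if $T^{-k}\Omega$ meets $\partial\Omega'$ for some $k\ge1$.

We claim that almost every box is cut by only finitely many boxes. Let $\tilde x\in\Omega$, and suppose $T^{-k}\Omega$ meets $\partial\Omega(o')$ with $k$ large. The projection of $T^{-k}\Omega$ has small diameter, so $T^{-k}x$ lies in the plaque of $o'$. By the contraction above, $|v(T^{-k}x)-\rho|\le e^{-\kappa k}$. By Borel–Cantelli this happens for only finitely many $k$. For each fixed $k$ there are only finitely many $o'$, because the sets $\Psi_{o'}(B(\rho_0))$ are uniformly separated in a leaf. This proves the claim.

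Almost no box cuts itself, since leaves are not periodic. Take a countable algebra of measurable sets of boxes that separates boxes. For almost every $\Omega$, some set in the algebra contains $\Omega$ and none of the boxes cutting it. Hence, for some set $\mathcal S$ in the algebra, the boxes of $\mathcal S$ not cut by any box of $\mathcal S$ have positive measure. We keep only these.

Now (1) holds, and (2) holds because boxes are connected. By (2), the backward return time and the element $g$ are constant on each box, which gives (3). Finally, (4) follows from Proposition 3.3(b), applied along returns to a subset of $K$ on which $r(o,y)$ is bounded and $v(y)$ is bounded away from $\rho$. $\square$

Let $\eta$ be the partition of $K$ determined by the boxes. By (2) and (4), the partitions $T_K^{-j}\eta$ increase to the point partition.

### 4.3. Invariance of subspaces and of leafwise measures.

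We use Ledrappier's invariance principle [Led2] (see also [AV]) in the following form. Let $f$ be an invertible probability-preserving map, and let $\mathcal B$ be a $\sigma$-algebra with $f^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. If a $\mathcal B$-measurable, log-integrable linear cocycle over $f$ has only one Lyapunov exponent at almost every point, then every invariant measurable line field is $\mathcal B$-measurable.

**Proposition 4.2.** *Let $Y_x$ be an equivariant family of subspaces in a rational representation of $R$. Then $Y_x=r(x,y)Y_y$ for $y\in W^I(x)$.*

*Proof.* Passing to an exterior power, we may assume $Y_x$ is a line. By Lemma 3.4 and ergodicity, it lies in a fixed weight space. On that space the cocycle of Lemma 4.1(3) has only one exponent. The invariance principle, with $f=T_K^{-1}$ and $\mathcal B=\sigma(\eta)$, shows that $r(o,y)Y_y$ is almost surely constant on boxes.

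By Lemma 4.1(4), for almost every $x\in K$ the conclusion holds for $\mu_x^I$-almost every $y$. This property of $x$ is $\alpha$-invariant, so it holds almost everywhere. Any two points of a leaf having this property satisfy the conclusion. $\square$

**Proposition 4.3.** *For $y\in W^J(x)$ we have $\nu_x^\chi\propto r(x,y)\,\nu_y^\chi$. Moreover, $\mu_x^I$ is equivalent to $\int\mu_y^J\,d\mu_x^\chi(y)$.*

*Proof.* We use the equality case of an entropy inequality for partitions into rectangles, found in [KRV].

Let $p$ be the conditional measure on an atom of $\eta$, viewed on its box $\Omega$. Let $p^+$ and $p^\chi$ be its marginals. Fix $j\ge1$. By Lemma 4.1(2), the atoms of $T_K^{-j}\eta$ in $\Omega$ correspond to pairwise disjoint boxes $\Omega_i\subset\Omega$. Let $a_i=p(\Omega_i)$, and let $p_i^+,p_i^\chi$ be the marginals of $p$ conditioned on $\Omega_i$. Put
$$q_j=\sum_ia_i\,p_i^+\times p_i^\chi.$$
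The $i$th term is carried by $\Omega_i$. Hence the relative entropy of $q_j$ with respect to $p^+\times p^\chi$ is
$$
\begin{aligned}
\mathrm{KL}(q_j\,\|\,p^+\times p^\chi)&=\sum_ia_i\big(\log a_i+\mathrm{KL}(p_i^+\|p^+)+\mathrm{KL}(p_i^\chi\|p^\chi)\big)\\
&=H_p(i)-H_p(i\mid u_+)-H_p(i\mid u_\chi).
\end{aligned}
$$
Integrate over $K$, and apply Lemma 3.2 to the intersections of the atoms of $\eta$ with the leaves of $W^I$, $W^\chi$, and $W^J$. The result is
$$j\,\big(h^I(n)-h^\chi(n)-h^J(n)\big)\int_Kk\,d\mu,$$
which vanishes by Theorem 3.1. Therefore $q_j=p^+\times p^\chi$ for almost every box and all $j$. By Lemma 4.1(4), $q_j\to p$ weakly. So $p=p^+\times p^\chi$.

Using the exhaustion in Lemma 4.1(4), and then ergodicity, we find that $\nu_x^I$ is a product measure on $U_+\times U_\chi$ for almost every $x$. Its conditional measures on the two families of cosets are the lifts of the leafwise measures on $W^J$ and $W^\chi$. This gives the second assertion. It also shows that, in the chart $\Psi_x$, the lifts of $\mu^\chi_x$ and $\mu_y^\chi$ have proportional projections to $U_\chi$. If $y\in W^J(x)$, then $u(x,y)\in U_+$, and these projections are $\nu^\chi_x$ and $r(x,y)\nu_y^\chi$. $\square$

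## 5. KEY PROPOSITION AND PROOF OF THEOREM 2.1

Fix a coarse exponent $\chi$. Choose $b\in\ker\chi$ such that $\lambda(b)\ne0$ for every exponent $\lambda\notin\mathbb R\chi$. Put
$$J=\{\lambda:\lambda(b)>0\},\qquad I=J\cup\chi.$$
Then $I$ is admissible and $\chi$ is extreme in $I$. Write $\nu_x=\nu_x^\chi$, a measure on $U_\chi$. If $h^\chi=0$, then $\nu_x$ is a point mass and Theorem 2.1 holds with $V^\chi$ trivial. So assume $h^\chi\ne0$.

### 5.1. Invariance groups.

Let $S_x$ be the closed group of all $g\in U_\chi\rtimes R$ with $g\nu_x\propto\nu_x$. Let $N_x$ be the identity component of $\{u\in U_\chi:u\nu_x=\nu_x\}$.

**Lemma 5.1.** *The Lie algebra $\mathfrak n_x$ of $N_x$ is graded, and $S_x^0\cdot e=N_x$. The stabilizer of $0\in\mathbf E^\chi$ in $N_x$ is trivial.*

*Proof.* By (3) and Lemma 3.4, the Lie algebra $\mathfrak s_x$ is graded. So it is the sum of its intersections with $\mathfrak u_\chi$ and $\mathrm{Lie}(R)$. The character by which $S_x$ scales $\nu_x$ has an equivariant differential, which vanishes on $\mathfrak s_x\cap\mathfrak u_\chi$ by Lemma 3.4. Thus $\mathfrak n_x=\mathfrak s_x\cap\mathfrak u_\chi$, and the first two assertions follow.

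The map $u\mapsto u\cdot0$ is injective on the $\nu_x$-conull set $\{u(x,y)\}$. This set has full Haar measure in $\nu_x$-almost every coset $N_xu$. For such $u$, the stabilizer of $u\cdot0$ in $N_x$ is discrete. Being algebraic and unipotent, it is trivial. By (3), the last assertion holds at $\mu^\chi_x$-almost every point, hence $\mu$-almost everywhere. $\square$

Define $V^\chi(x)=\Psi_x(N_x\cdot0)$. By (3), these sets are the orbits of one group on each $W^\chi$-leaf. Orbits of unipotent groups on affine space are closed, so (a) and (b) of Theorem 2.1 follow from Lemma 5.1. The injectivity used in its proof also shows that, on a conull set, $y\in V^\chi(x)$ if and only if $u(x,y)\in N_x$.

### 5.2. Key proposition.

Choose $n\in\mathbb Z^d$ with $\chi(n)>0$ such that $\lambda(n)$ and $\lambda(b)$ have opposite signs for all $\lambda\notin\mathbb R\chi$. Let $T=\alpha(n)$. It is aperiodic, expands $W^\chi$, and contracts $W^J$. By Theorem 3.1,
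$$h_\mu(T)=h_\mu(T^{-1})=h^J(-n)+h^{-\chi}(-n).\tag{4}$$

**Proposition 5.2.** *For every $\varepsilon>0$ there are a countably generated $T$-invariant $\sigma$-algebra $\mathcal Z$ and a $T$-invariant set $X_\varepsilon\in\mathcal Z$ with $\mu(X_\varepsilon)>1-\varepsilon$ such that*

(a) *if $x,y\in X_\varepsilon$ lie in the same atom of $\mathcal Z$ and the same $W^\chi$-leaf, then $y\in V^\chi(x)$;*

(b) *the entropy of $T$ on $\mathcal Z$ is at most $h^{-\chi}(-n)+\varepsilon$.*

*Proof.* **Step 1: a cross-section.** Let $\mathcal M$ be the standard Borel space of non-zero Radon measures on $U_\chi$ modulo scalars, and let $F(x)\in\mathcal M$ be the class of $\nu_x$. The group $R$ acts on $\mathcal M$, and $F$ is equivariant.

By a theorem of Kechris [Kec], valid for every Borel action of a second countable locally compact group, there are a Borel set $\mathcal C\subset\mathcal M$ meeting every orbit and a neighborhood $\mathcal V$ of $e$ in $R$ such that $\mathcal Vz\cap\mathcal C=\{z\}$ for all $z\in\mathcal C$. Choose a measurable $g\colon M\to R$ with $g(x)F(x)\in\mathcal C$.

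Realize $R$ as a closed linear group, and let $R(t)=\{r:\|r^{\pm1}\|\le t\}$. This set is covered by polynomially many sets of diameter $c_0/t$ in the matrix norm. If $c_0$ is small, two elements $r,r'$ of one such set satisfy $r'r^{-1}\in\mathcal V$. Hence there are $C_0$ and $q$ with
$$\#\big(R(t)z\cap\mathcal C\big)\le C_0t^q\qquad\text{for all }z\in\mathcal M,\ t\ge1.\tag{5}$$

**Step 2: the factor.** Put $\varepsilon'=\varepsilon/2q$. Choose a compact set $K_0$ with $\mu(K_0)>1-\varepsilon$ such that

(i) $g$ and $\Psi$ are continuous on $K_0$;

(ii) some neighborhood $\mathcal O$ of the identity satisfies $S_x\cap\mathcal O\subset S_x^0$ for all $x\in K_0$;

(iii) $\|(\delta_{kn}c(-kn,x))^{\pm1}\|\le C_1e^{\varepsilon'k}$ whenever $k\ge0$ and $x,T^{-k}x\in K_0$.

Let $X_\varepsilon$ be the $T$-saturation of $K_0$. By Rokhlin's lemma there are sets $K\subset K_0$ of arbitrarily small measure with the same saturation. We specify $\mu(K)$ in Step 3. Define
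$$\zeta(x)=g(x)F(x)\ \text{ for }x\in K,\qquad\zeta(x)=*\ \text{ for }x\notin K,$$
and let $\mathcal Z$ be generated by the maps $\zeta\circ T^k$, $k\in\mathbb Z$.

We verify (a). For infinitely many $k>0$, both $x_k=T^{-k}x$ and $y_k=T^{-k}y$ lie in $K$, and $\zeta(x_k)=\zeta(y_k)$. By (3),
$$\sigma_k=(\Psi_{x_k}^{-1}\Psi_{y_k})\,g(y_k)^{-1}g(x_k)\in S_{x_k}.$$
The leafwise distance from $x_k$ to $y_k$ tends to $0$, so $\sigma_k\to e$ by (i). For large $k$, (ii) and Lemma 5.1 give $u(x_k,y_k)=\sigma_k\cdot e\in N_{x_k}$. By equivariance, $y\in V^\chi(x)$.

**Step 3: coding the past of $\zeta$.** For $x\in K$, let $k=k(x)$ be the first backward return time to $K$. Since dilations are central in $R$,
$$\zeta(T^{-k}x)=\big[g(T^{-k}x)\,\delta_{kn}c(-kn,x)\,g(x)^{-1}\big]\,\delta_{-kn}\zeta(x).$$
By (i) and (iii), the bracket lies in $R(C_2e^{\varepsilon'k})$, with $C_2$ independent of $K$. Fix a Borel linear order on $\mathcal C$. By (5), $\zeta(T^{-k}x)$ is determined by $\zeta(x)$, by $k(x)$, and by an index $i(x)\le C_3e^{q\varepsilon'k(x)}$.

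Let $\mathcal Q$ be the countable partition consisting of $M\smallsetminus K$ and the level sets of $(k,i)$ in $K$. We have $\int_Kk\,d\mu\le1$. So the partition consisting of $M\smallsetminus K$ and the level sets of $k$ has entropy $O(\mu(K)\log\mu(K)^{-1})$. The index adds at most $\mu(K)\log C_3+q\varepsilon'$. We take $\mu(K)$ so small that
$$H_\mu(\mathcal Q)\le\varepsilon.$$

**Step 4: entropy given a stable plaque.** Let $\eta$ be an increasing generator for $W^J$ and $T^{-1}$. For a partition $\mathcal A$, write $\mathcal A_\ell=\bigvee_{j=0}^{\ell-1}T^j\mathcal A$. Let $\mathcal A$ be finite and measurable with respect to the maps $\zeta\circ T^j$, $|j|\le j_0$. We claim that
$$\limsup_{\ell\to\infty}\tfrac1\ell H_\mu(\mathcal A_\ell\mid\eta)\le\varepsilon.\tag{6}$$

By Proposition 4.3, the $R$-orbit of $F$ is constant on atoms of $\eta$. It is also constant along $T$-orbits. So each $\zeta\circ T^j$ takes countably many values on an atom of $\eta$, and these can be enumerated measurably.

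For $x\in X_\varepsilon$, let $j_1\ge j_0$ be the first time at which $T^{j_1}x\in K$. Let $\mathcal D$ be the countable partition recording $j_1$, the index of $\zeta(T^{j_1}x)$ in this enumeration, and the $\mathcal Q$-name of $x$ from time $0$ to time $j_1$. We let $M\smallsetminus X_\varepsilon$ be one further atom. By Step 3,
$$\mathcal A_\ell\le\eta\vee\mathcal D\vee\mathcal Q_{\ell+j_0}.$$
Given $\theta>0$, merge atoms of $\mathcal D$ of total measure less than $\theta$ to obtain a finite partition $\mathcal D'$. Then
$$H_\mu(\mathcal A_\ell\mid\eta)\le H_\mu(\mathcal D')+(\ell+j_0)\varepsilon+\theta\ell\log\#\mathcal A,$$
and (6) follows.

**Step 5: removing the conditioning.** Let $\mathcal B\le T\eta$ be a finite partition. Since $\eta\vee\mathcal B_j\le T^j\eta$, the chain rule gives $H_\mu(\mathcal B_\ell\mid\eta)\ge\ell H_\mu(\mathcal B\mid\eta)$. Mutual information with $\eta$ increases under refinement, so
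$$
\begin{aligned}
H_\mu(\mathcal A_\ell)-H_\mu(\mathcal A_\ell\mid\eta)&\le H_\mu((\mathcal A\vee\mathcal B)_\ell)-H_\mu((\mathcal A\vee\mathcal B)_\ell\mid\eta)\\
&\le\ell\,h_\mu(T)-\ell\,H_\mu(\mathcal B\mid\eta)+o(\ell).
\end{aligned}
$$
As $\mathcal B$ increases to $T\eta$, the number $H_\mu(\mathcal B\mid\eta)$ tends to $h^J(-n)$. By (4) and (6), we get $h_\mu(T,\mathcal A)\le h^{-\chi}(-n)+\varepsilon$. Such partitions $\mathcal A$ are dense among finite $\mathcal Z$-measurable partitions, which proves (b). $\square$

### 5.3. Proof of Theorem 2.1.

It remains to prove (c) and (d). Let $\xi$ be an increasing generator for $W^\chi$ and $T$. Let $\xi^V$ be its refinement by the leaves of $V^\chi$. This partition is measurable, since within an atom of $\xi$ it is given by the cosets of a closed subgroup. Its conditional measures are restrictions of Haar measure on $N_x$.

Along returns, the conditional information of $T^{-k}\xi$ given $\xi^V$ therefore equals $\log|\det\mathrm{Ad}(c(kn,x))|_{\mathfrak n_x}|+O(1)$. By Proposition 3.3(b) and the ergodic theorem,
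$$H_\mu(T^{-1}\xi\mid\xi^V)=\sum_{\lambda\in\chi}d_\lambda\lambda(n).\tag{7}$$
This gives the lower bound in (1).

Let $\mathcal Z$ be as in Proposition 5.2. For a finite $\mathcal Z$-measurable partition $\mathcal A$, the chain rule gives
$$\ell\,h^\chi(n)=H_\mu(T^{-\ell}\xi\mid\xi)\le H_\mu\Big(\bigvee_{j=0}^{\ell-1}T^{-j}\mathcal A\Big)+\ell\,H_\mu(T^{-1}\xi\mid\xi\vee\mathcal A).$$
Let $\ell\to\infty$, and then let $\mathcal A$ increase to $\mathcal Z$. We obtain
$$h^\chi(n)\le h^{-\chi}(-n)+\varepsilon+H_\mu(T^{-1}\xi\mid\xi\vee\mathcal Z).$$
On $X_\varepsilon$, the partition $\xi\vee\mathcal Z$ refines $\xi^V$. So, with $j$ the conditional information of $T^{-1}\xi$ given $\xi$,
$$H_\mu(T^{-1}\xi\mid\xi\vee\mathcal Z)\le H_\mu(T^{-1}\xi\mid\xi^V)+\int_{M\smallsetminus X_\varepsilon}j\,d\mu.$$
Letting $\varepsilon\to0$ proves (1) for our $n$. Each term of (1) is linear and non-negative on the half-space $\chi>0$, hence is a multiple of one fixed $\lambda\in\chi$. So (1) holds on the whole half-space.

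If $h^{-\chi}=0$, then (1) and (7) give $H_\mu(T^{-k}\xi\mid\xi^V)=H_\mu(T^{-k}\xi\mid\xi)$ for all $k\ge1$. Thus $T^{-k}\xi$ and $\xi^V$ are independent given $\xi$. Since $T^{-k}\xi$ increases to the point partition, $\xi^V=\xi$ mod $0$. Applying powers of $T$, we see that $\nu_x$ is Haar measure on $N_x$. This proves (d). $\square$

We record what the proof gives for the lifted measures.

**Corollary 5.3.** *Let $\chi$ be extreme in an admissible set $I'$, and suppose $h^\chi=0$ or $h^{-\chi}=0$. In the charts for $W^{I'}$, the measure $\nu_x^\chi$ is Haar measure on a connected subgroup $N_x\subset U_\chi$ in which the stabilizer of $0$ is trivial.*

*Proof.* We may choose $b$ above so that $I'\subset I$. Restrict all maps to $\mathbf E^{I'}$ and use Proposition 3.3(d). $\square$

## 6. PROOF OF THEOREM 2.2

For use in Section 7, we control the Oseledets splitting along the leaves together with the measure.

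### 6.1. Parallel transport.

Let $\mathbb Z^{d+1}$ act on $TM$ by $\hat\alpha(n,j)v=e^jD\alpha(n)v$. This action extends smoothly to the closed manifold $\mathbb P(TM\oplus\mathbb R)$. View $\mu$ as a measure on the zero section. Its exponents are the functionals $\lambda(n)$ and the *fiber exponents* $\lambda(n)+j$, for $\lambda\in\mathcal L$.

If $I$ is admissible for $\alpha$, then both $I$ and its union $\hat I$ with all fiber exponents are admissible for $\hat\alpha$. The leaf of $\hat I$ through $x$ is $TM|_{W^I(x)}$. If $\chi$ is extreme in $I$, it is extreme in $\hat I$, and its foliation and entropy are unchanged.

Let $\mathbf E=\bigoplus_{\lambda\in\mathcal L}\mathbf E_\lambda$. Proposition 3.3 gives charts
$$\hat\Psi_x\colon\mathbf E^I\times\mathbf E\to TM|_{W^I(x)},$$
and we may take $\Psi_x=\hat\Psi_x(\cdot,0)$. Elements of the associated groups $\hat R$ and $\hat U_I$ commute with scaling of $\mathbf E$, so they have the form
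$$(z,v)\mapsto(gz,A(z)v).\tag{8}$$

In particular, this is the form of $\hat\alpha(0,1)$ in the chart. That map fixes the zero section and multiplies its normal bundle by $e$, so $g=\mathrm{id}$ and $A(z)=e\cdot\mathrm{Id}$. Hence $\hat\Psi_x(z,v)=e^j\hat\Psi_x(z,e^{-j}v)$. Letting $j\to\infty$ shows that $\hat\Psi_x$ is a vector bundle map.

For $y\in W^I(x)$, write $\hat u(x,y)(0,v)=(z_x(y),B_x(y)v)$. Define $\Pi_{x,y}\colon T_xM\to T_yM$ by
$$\Pi_{x,y}\hat\Psi_x(0,v)=\hat\Psi_x\big(z_x(y),B_x(y)v\big)=\hat\Psi_y\big(\hat r(x,y)^{-1}(0,v)\big).$$
These linear maps preserve the Oseledets splitting, commute with $D\alpha$, and satisfy $\Pi_{y,y'}\Pi_{x,y}=\Pi_{x,y'}$. By Proposition 3.3(d) they do not depend on the charts, and they do not change when $I$ is enlarged.

Let $G_0=\prod_\lambda\mathrm{GL}(\mathbf E_\lambda)$. An *Oseledets frame* at $x$ is an isomorphism $\mathbf E\to T_xM$ taking each $\mathbf E_\lambda$ to $E_\lambda(x)$.

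**Lemma 6.1.** *Consider the bundle associated to the Oseledets frames by a rational representation of $G_0$. Every $\alpha$-invariant measurable subbundle or section is graded and $\Pi$-invariant.*

*Proof.* A section $s$ may be replaced by the line spanned by $(1,s)$. Gradedness follows as in Lemma 3.4. Now repeat the proof of Proposition 4.2 for $\hat I$ and an element $\hat\alpha(n,j)$, but apply the invariance principle to the cocycle of $\hat\alpha(n,0)$. The two elements act identically on $(M,\mu)$. Their induced cocycles differ by a central dilation depending only on the return time, so Lemma 4.1(3) still holds. $\square$

### 6.2. Induction on the number of coarse exponents.

**Proposition 6.2.** *Assume the hypothesis of Theorem 2.2, and let $I$ be admissible. For almost every $x$ there is a smooth, Zariski closed subvariety $\Gamma^I_x\subset\mathbf E^I\times\mathrm{End}(\mathbf E)$ such that*

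(1) *$\Gamma_x^I$ contains $(0,\mathrm{Id})$ and lies in $\mathbf E^I\times\mathrm{GL}(\mathbf E)$;*

(2) *the projection to $\mathbf E^I$ embeds $\Gamma_x^I$ as a closed submanifold, whose image under $\Psi_x$ is tangent at $x$ to $\bigoplus_{\lambda\in I}V_\lambda(x)$;*

(3) *the map $y\mapsto(z_x(y),B_x(y))$ carries $\mu_x^I$ to a measure equivalent to volume on $\Gamma_x^I$.*

*Proof.* For $I=\varnothing$ take $\Gamma_x^I=\{(0,\mathrm{Id})\}$. Otherwise let $\chi$ be extreme in $I$, and assume the result for $J=I\smallsetminus\chi$.

Let an element (8) of $\hat U_I$ act on $\mathbf E^I\times\mathrm{End}(\mathbf E)$ by $(z,B)\mapsto(gz,A(z)B)$. Let an element (8) of $\hat R$ act by $(z,B)\mapsto(gz,A(z)BA(0)^{-1})$. The variety $\Gamma_x^J$ is the support of the measure in (3), so it is equivariant. The polynomial functions form a union of rational representations of $\hat R$. Applying Proposition 4.2 to the ideal of $\Gamma_x^J$, we get
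$$\hat r(x,y)\,\Gamma_y^J=\Gamma_x^J\qquad\text{for }y\in W^\chi(x).$$

For $y\in W^\chi(x)$ and $y'\in W^J(y)$ we have
$$\hat u(x,y')=\hat u(x,y)\cdot\hat r(x,y)\,\hat u(y,y')\,\hat r(x,y)^{-1}.$$
So the map in (3) carries $\mu_y^J$ to the volume class on $\hat u(x,y)\Gamma_x^J$. By Corollary 5.3 for $\hat\alpha$, the image of $\mu_x^\chi$ under $y\mapsto\hat u(x,y)$ is Haar measure on a group $N_x\subset\hat U_\chi$. Put $\Gamma_x^I=N_x\cdot\Gamma_x^J$.

Since $\chi$ is extreme, the projection $\mathbf E^I\to\mathbf E^\chi$ commutes with $N_x$. The orbit $N_x\cdot0$ is free and Zariski closed. Hence the action map is an algebraic isomorphism from $N_x\times\mathbf E^J\times\mathrm{End}(\mathbf E)$ onto the preimage of $N_x\cdot0$. The same holds with the factor $\mathrm{End}(\mathbf E)$ omitted. So $\Gamma_x^I$ is smooth and Zariski closed, and satisfies (1) and (2). Property (3) follows from the second assertion of Proposition 4.3. $\square$

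*Proof of Theorem 2.2.* Apply Proposition 6.2 to $I=\{\lambda:\lambda(n)>0\}$. Formula (2) follows from Theorems 2.1 and 3.1. For hyperbolic measures, the pointwise dimension is the sum of the stable and unstable dimensions [BPS]. $\square$

## 7. PROOF OF THEOREM 2.3 AND COROLLARY 2.4

Assume $\mu$ is hyperbolic and TNS. By Theorem 2.2, each of conditions (2) and (3) of Theorem 2.3 is equivalent to $d_\lambda=m_\lambda$ for all $\lambda$. Condition (1) implies this equality by Pesin's entropy formula. Conversely, the equality makes the stable and unstable conditional measures of a regular element absolutely continuous, and then $\mu$ is absolutely continuous [Led1]. We assume these conditions from now on.

### 7.1. Nilpotent groups acting on frames.

Let $I$ be admissible. By Proposition 6.2, $y\mapsto\Pi_{x,y}$ agrees almost everywhere with a $C^\infty$ family of isomorphisms defined on all of $W^I(x)$. The fields $X_v(y)=\Pi_{x,y}v$, for $v\in E^I(x)$, frame this leaf.

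The tensor $(v,w)\mapsto[X_v,X_w](x)$ is $\alpha$-invariant. By Lemma 6.1 it is graded and $\Pi$-invariant. So the fields $X_v$ form a Lie algebra. It is nilpotent, since its weights lie in an open half-space.

There is a local diffeomorphism from the corresponding simply connected group to $W^I(x)$, taking $e$ to $x$ and left-invariant fields to the $X_v$. By equivariance, contraction, and recurrence, it extends to a global diffeomorphism. For $I=\chi$, the measure $\mu_x^\chi$ has a smooth positive density with respect to Haar measure. Ratios of this density are unchanged by backward iteration and tend to $1$ along returns. So $\mu_x^\chi$ is Haar measure.

Let $L\subset G_0$ be the algebraic hull of the derivative cocycle, and let $P$ be the corresponding invariant measurable $L$-bundle of Oseledets frames. The group $L$ is amenable, and every invariant measurable tensor is constant in the frames of $P$ [Zim, §9.2]. By Chevalley's theorem, $P$ is defined by an invariant line field in an associated bundle. So $P$ is $\Pi$-invariant by Lemma 6.1. Equip $P$ with the measure $m$ obtained from $\mu$ and left Haar measure on $L$.

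Each $\mathbf E^I$ now carries a fixed $L$-invariant bracket, compatible with inclusions. Let $N^I$ be the corresponding group. The flows of the fields $X_v$, together with parallel transport of frames, define a right action of $N^I$ on $P$ mod $0$. It commutes with $\alpha$ and satisfies
$$(p\circ l)\cdot g=(p\cdot l(g))\circ l\qquad(p\in P,\ l\in L,\ g\in N^I).$$

The group $N^\chi$ preserves $m$. Indeed, parallel transport preserves the fiber measures, so the leafwise measures of $m$ on $N^\chi$-orbits are the Haar measures $\mu^\chi_x$. Since the groups $N^\chi$, $\chi\subset I$, generate $N^I$, this group also preserves $m$.

Call $l\in L$ *dominated* if no eigenvalue of $l$ on $\mathbf E$ has the same modulus as an eigenvalue of $\mathrm{Ad}(l)$ on $\mathrm{Lie}(G_0)$. In particular, $l$ has no eigenvalue of modulus one. Let $n$ be regular. In any measurable section of $P$, the derivative of $\alpha(kn)$ is $\delta_{kn}$ times a factor that is subexponential along returns. Since $\delta_{kn}$ is central in $G_0$, this derivative is dominated at large return times.

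**Lemma 7.1.** *The group $N$ of transformations of $(P,m)$ generated by all $N^\chi$ is a simply connected nilpotent Lie group with Lie algebra $\mathbf E$. The group $L$ acts on it by automorphisms.*

*Proof.* Since $\mu$ is TNS, there is a plane in $\mathbb R^d$ on which distinct coarse exponents restrict to linearly independent functionals. Order them cyclically as $\chi_1,\dots,\chi_r$. The exponents in any angular interval of length less than $\pi$ form an admissible set $I$. The group $N^I$ is then the product of its subgroups $N^{\chi_i}$, taken in order.

Fix $i$. Let $I'$ and $I''$ be the sets of exponents in the two open half-planes bounded by $\mathbb R\chi_i$, with $I'$ following $\chi_i$. By TNS, $\mathcal L=\chi_i\cup I'\cup I''$. The group $N^{\chi_i}$ normalizes both $N^{I'}$ and $N^{I''}$, so
$$g\,g'g''=(gg'g^{-1})(gg''g^{-1})\,g$$
shows that $N^{\chi_i}N^{I'}N^{I''}=N^{I'}N^{I''}N^{\chi_i}$. Thus the set $N^{\chi_1}\cdots N^{\chi_r}$ is unchanged by cyclic rotation of the factors, and rotation is a polynomial change of coordinates. This set is therefore invariant under left multiplication by every $N^{\chi_i}$. So it equals $N$, and multiplication is given by polynomial formulas.

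We check that the coordinates are unique. Write $N=N^uN^s$, where the factors correspond to complementary half-planes. They act along the unstable and stable manifolds of a regular element. Let $\Delta\subset N^u\times N^s$ be the closed subgroup of pairs inducing the same transformation. A one-parameter subgroup of $\Delta$ would give a non-zero vector in $E^u\cap E^s$, so $\Delta$ is discrete. It is $L$-invariant, hence fixed pointwise by the identity component of $L$. That component contains a dominated element, so $\Delta$ is trivial.

Thus $N$ is a Lie group diffeomorphic to $\mathbf E$. Its Lie algebra has an automorphism with no eigenvalue of modulus one, so it is nilpotent [Jac]. $\square$

### 7.2. The developing map.

For $p\in P$ and $g=g^ug^s\in N$, put $\Phi_p(g)=(p\cdot g^u)\cdot g^s$. Let $\varphi_p(g)\in M$ be its base point.

**Claim 7.2.** *For almost every $p$, the group $N$ is, mod $0$, a countable union of sets on which $\varphi_p$ is injective and identifies the class of Haar measure with the class of $\mu$.*

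*Proof.* The map $\varphi_p$ sends $N^u$ diffeomorphically onto an unstable manifold. It sends almost every coset $g^uN^s$ diffeomorphically onto the stable manifold of $\varphi_p(g^u)$. So $N$ is covered mod $0$ by countably many sets, each of which is mapped injectively, after a forward iterate, into a family of local stable manifolds through a Pesin set in a small unstable disc.

By absolute continuity of the stable lamination [BP, Chapter 8], Haar measure corresponds to the Lebesgue class on each such set. Since $N$ preserves $m$, the point $\varphi_p(g)$ almost surely lies where the density of $\mu$ is positive. $\square$

By Fubini's theorem, for almost every $(p,g)$ we have $\varphi_{\Phi_p(g)}=\varphi_p(g\,\cdot)$ almost everywhere. Also $\varphi_{p\circ l}=\varphi_p\circ l$ and $\varphi_{\alpha(n)p}=\alpha(n)\circ\varphi_p$. Hence, if two typical pairs satisfy $\varphi_{p'}(g')=\varphi_p(g)$, then for some $l\in L$,
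$$\Phi_{p'}(g')=\Phi_p(g)\circ l\qquad\text{and}\qquad\varphi_{p'}=\varphi_p\circ(g\,l\,g'^{-1}).\tag{9}$$
Here $N\rtimes L$ acts on $N$ by affine maps.

Fix a typical $p$. Write $\varphi=\varphi_p$, let $M_0$ be its essential image, and let
$$\Lambda=\{\gamma\in N\rtimes L:\varphi\circ\gamma=\varphi\text{ almost everywhere}\}.$$
This group is closed, and it is discrete by Claim 7.2. It acts essentially freely, since a non-trivial affine map has a null fixed set. By (9), the fibers of $\varphi$ are the $\Lambda$-orbits mod $0$. So $\varphi$ identifies $\Lambda\backslash N$ with $M_0$, and $\mu(M_0)>0$.

By (9) again, each $\alpha(n)M_0$ is equal to $M_0$ or disjoint from it, mod $0$. The stabilizer $Z$ of $M_0$ therefore has finite index, and by ergodicity the translates of $M_0$ cover $M$. Each $n\in Z$ has an affine *lift* $A_n\in N\rtimes L$, which normalizes $\Lambda$ and satisfies $\alpha(n)\circ\varphi=\varphi\circ A_n$.

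Let $\mathcal F\subset N$ be a measurable fundamental domain for $\Lambda$. By (9), the values of the derivative cocycle in the frames $\Phi_p(g)$, $g\in\mathcal F$, are linear parts of lifts. So some regular $n_0\in Z$ has a lift $A$ with dominated linear part.

Let $f(g)\,dg$ be the lift of $\mu|_{M_0}$ to $N$. The map $(g,l)\mapsto\Phi_p(g)\circ l$ pulls $m$ back to $f(g)\,dg\,dl$. It intertwines $(g,l)\mapsto(g\,l(g'),l)$ with the action of $g'\in N$, which preserves $m$. So $f$ is constant. Thus $\Lambda$ and all lifts preserve Haar measure, and $\mathcal F$ has finite volume.

Finally, $\alpha(n_0)$ has no non-trivial zero entropy factor on $M_0$. Indeed, by [LY, Theorem B], a set in its Pinsker $\sigma$-algebra is saturated mod $0$ by stable manifolds, and also by unstable manifolds. The preimage of such a set in $P$ is $N$-invariant, so its preimage under $\varphi$ is null or conull.

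### 7.3. The group $\Lambda$.

**Proposition 7.3.** *$\Lambda$ contains a lattice of $N$ with finite index.*

*Proof.* The group $\Lambda$ is discrete in the amenable algebraic group $N\rtimes L$, so it is amenable. By the Tits alternative it is virtually solvable. Let $\Lambda'$ be its intersection with the Zariski identity component of its Zariski closure. After replacing $A$ and $n_0$ by a common power, the Zariski closure $H$ of $\langle\Lambda',A\rangle$ is Zariski connected and solvable.

The unipotent elements of $\Lambda'$ form a subgroup $\Lambda_u$. Its Zariski closure $B$ is a connected unipotent group, normalized by $\Lambda$ and $A$, in which $\Lambda_u$ is a cocompact lattice. Commutators in $\langle\Lambda',A\rangle$ are unipotent and lie in $\Lambda'$. Hence $H/B$ is abelian.

We show that $\Lambda B$ acts ergodically on $N$. The $H$-orbits form a measurable partition of $N$, because the action is algebraic. On almost every such orbit, the $\Lambda'B$-invariant sets are the measurable subsets of a quotient of $H/B$ by a closed subgroup. On this abelian group $A$ acts by a translation. So the factor of $\Lambda'\backslash N$ defined by the $\Lambda'B$-invariant sets has zero entropy for $A$. The $\Lambda B$-invariant sets define a smaller factor, which is also a factor of $\Lambda\backslash N=M_0$. It is therefore trivial.

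The group $\Lambda B$ is closed and contains $\Lambda$ as a cocompact lattice. For almost every $g\in N$,
$$\int_{\Lambda B}\mathbf 1_{\mathcal F}(\gamma g)\,d\gamma=\mathrm{vol}(\Lambda\backslash\Lambda B)\in(0,\infty).\tag{10}$$
The image of $\mathbf 1_{\mathcal F}(\gamma g)\,d\gamma$ under $\gamma\mapsto\gamma g$ is thus a finite non-zero measure. It is carried by the orbit of $g$ and depends only on that orbit. By ergodicity it is almost surely constant, so one $\Lambda B$-orbit is conull.

Consequently some $B$-orbit has positive measure, and is therefore open. It is closed because $B$ is unipotent. So $B$ is transitive on $N$. By (10) its stabilizers have finite Haar measure, and hence are trivial.

The linear part of $A$ has no eigenvalue $1$, so $A$ fixes a point of $N$. After conjugating by a translation, we may assume $A\in L$. Since $A$ is dominated, the $\mathrm{Ad}(A)$-invariant space $\mathrm{Lie}(B)$ is the sum of its intersections with $\mathrm{Lie}(N)$ and $\mathrm{Lie}(L)$. The second intersection is zero, because $B$ acts freely. Thus $B=N$, and $\Lambda_u$ is a lattice in $N$. It has finite index in $\Lambda$ because $\mathcal F$ has positive volume. $\square$

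*Proof of Theorem 2.3.* Section 7.2 and Proposition 7.3 give $Z$, $M_0$, $N$, $\Lambda$, and $\varphi$. The linear parts of $\Lambda$ form a finite group. So for $n\in Z$, the eigenvalues on $\mathbf E_\lambda$ of the linear part of $A_n$ have modulus $e^{\lambda(n)}$. They are algebraic units, since $A_n$ normalizes the lattice $\Lambda\cap N$.

The unstable leaves of $A_n$ are therefore the cosets $gN^I$, where $I=\{\lambda:\lambda(n)>0\}$. On almost every such coset, $\varphi$ agrees almost everywhere with the diffeomorphism onto $W^I(\varphi(g))$ constructed in Section 7.1. $\square$

*Proof of Corollary 2.4.* The measure of maximal entropy is unique, so it is $\alpha$-invariant and ergodic. It is hyperbolic, and its stable and unstable conditional measures have full support in their leaves. Thus condition (3) of Theorem 2.3 holds. $\square$
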